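\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\D{\mathbb D}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\lc{\lesssim}
\def\gc{\gtrsim}

\begin{document}

\title[Restriction to generic submanifolds]
{Restriction of Fourier transforms to generic submanifolds of large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $L^q\to L^p$ estimates for the Fourier extension operator of a generic smooth piece of $d$-dimensional submanifold of $\R^N$. Here $d\ge2$ is arbitrary, and $N$ is large and not of the form $\binom{k+d}{d}-1$. The range has the same form as in Drury's theorem for nondegenerate curves, and a weak type estimate holds at the endpoint.
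\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\Phi$ be a smooth map of a cube $U\subset\R^d$ into $\R^N$, and let
$$Ef(\xi)=\int_U f(x)\,e(\xi\cdot\Phi(x))\,dx,\qquad e(t)=\exp(2\pi i\operatorname{Re}t).$$
In its adjoint form, Stein's restriction problem asks for which $p,q\in[1,\infty]$
\begin{equation}\label{ext}
\|Ef\|_{L^p(\R^N)}\le C\|f\|_{L^q(U)}.
\end{equation}
For nondegenerate curves the answer is known in every codimension. With $K=N(N+1)/2$ it is
\begin{equation}\label{range}
p>K+1,\qquad p\ge Kq'.
\end{equation}
Sufficiency is due to Drury \cite{D}, and the necessity of the first condition goes back to Arkhipov, Karatsuba and Chubarikov \cite{AKC}. For $N\ge3$, Bak, Oberlin and Seeger \cite{BOS1} proved the endpoint estimate
\begin{equation}\label{weak}
\|Ef\|_{L^{K+1,\infty}(\R^N)}\le C\|f\|_{L^{K+1}(U)}.
\end{equation}

For $d\ge2$ the sharp results mostly concern manifolds governed by their second derivatives; see \cite{Ch}, \cite{M}, \cite{BL}, \cite{DV}, and the recent preprint \cite{O} on positively curved surfaces in $\R^3$. Beyond that there are results for special manifolds, such as complex curves \cite{BH}. The closest one to ours is due to Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}. They treat the surface given by all monomials in two variables up to a fixed degree, and find the sharp $L^\infty\to L^p$ range when the critical exponent is an even integer. We know of no open class of manifolds with $d\ge2$ and $N>d(d+3)/2$ for which the range of \eqref{ext} had been determined. We determine it for generic manifolds of any dimension, provided that the codimension is large.

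Put $n_m=\binom{m+d}{d}-1$ and $K_m=\binom{m+d}{d+1}$. Define $k$, $r$ and $K$ by
\begin{equation}\label{defK}
n_{k-1}<N\le n_k,\qquad r=N-n_{k-1},\qquad K=K_{k-1}+\frac{kr}{d}.
\end{equation}
Then $dK$ is the least possible sum of the degrees of $N$ distinct nonconstant monomials, the homogeneous dimension of Gressman \cite{G}. Our first hypothesis is the following.
\begin{itemize}
\item[(A)] The vectors $\partial^\alpha\Phi(0)$ with $1\le|\alpha|<k$ are linearly independent, and those with $1\le|\alpha|\le k$ span $\R^N$.
\end{itemize}
Consider those functions $\xi\cdot(\Phi-\Phi(0))$ which are $O(|x|^k)$. Under (A) their Taylor polynomials of degree $k$ form an $r$-dimensional subspace $V$ of the space $\cH_k$ of forms of degree $k$. Let $g_1,\dots,g_r$ be a basis of $V$. The second hypothesis involves a parameter $\sigma\ge0$.
\begin{itemize}
\item[(B$_\sigma$)] There is $c>0$ such that for all $L\in GL_d(\C)$
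$$\|(g_1\circ L)\wedge\dots\wedge(g_r\circ L)\|\ge c\,|\det L|^{kr/d}\Big(\frac{\|L\|^d}{|\det L|}\Big)^{\sigma}.$$
\end{itemize}
Condition (B$_0$) says that $V$ is semistable under $SL_d$, which is the notion of curvature used in \cite{G}. Condition (B$_\sigma$) asks for stability with a definite margin.

\begin{theorem}\label{main}
Let $d\ge2$ and $k\ge5d^4$. Suppose that $\Phi$ is smooth near $0$ and satisfies {\rm(A)} and {\rm(B$_\sigma$)} with $\sigma=2d+9$. If $U$ is a sufficiently small cube centered at $0$, then \eqref{weak} holds, and \eqref{ext} holds if and only if $p$ and $q$ satisfy \eqref{range}.
\end{theorem}

For comparison, the Stein--Tomas argument with the decay rate $|\xi|^{-1/k}$ gives estimates for $p>2k(N-d)+2$, whereas $K\le kN/d$. The next theorem shows that the hypotheses are generic.

\begin{theorem}\label{generic}
Let $d\ge2$, $k\ge5d^4$ and $n_{k-1}<N<n_k$.

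{\rm(i)} The hypotheses of Theorem \ref{main} hold whenever the $k$-jet of $\Phi$ at $0$ lies outside a closed semialgebraic set of codimension greater than $\min\{d,N-n_{k-1},n_k-N\}$.

{\rm(ii)} Suppose that $n_{k-1}+d\le N\le n_k-d$, and let $M$ be a compact $d$-manifold with a smooth positive measure. For an open dense set of smooth embeddings $\Phi:M\to\R^N$, the conclusions of Theorem \ref{main} hold with $M$ in place of $U$.
\end{theorem}

The values $N=n_k$ cannot in general be included; see \S\ref{further}. The bound $5d^4$ has not been optimized, but the method does need $k$ to be large and gives nothing in small codimension.

{\it This paper:} We reprove a complex form of Drury's theorem by the method of offspring curves of \cite{D}, \cite{DM}, in the form used by Bak, Oberlin and Seeger \cite{BOS2}. There a product of extension operators is decomposed according to the size of a Vandermonde Jacobian, and an a priori finite constant is estimated in terms of itself. In \S\ref{tech} we apply that theorem one variable at a time to monomial manifolds over $\C$. This loses a lower order term in the exponent. The loss is more than recovered for $d+1$ functions supported near affinely independent points, because such a configuration degenerates to a product of smaller monomial manifolds. We work over $\C$ because there $L^2$ estimates essentially survive perturbation. Theorem \ref{main} is proved in \S\ref{pfmain}, examples are given in \S\ref{examples}, and Theorem \ref{generic} is proved in \S\ref{pfgeneric}. Two lemmas are postponed to \S\ref{lemmas}, and \S\ref{further} contains complements.

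\section{The main technical estimate}\label{tech}

In this section all variables and coefficients are complex, and $\D$ is the unit disc. For a polynomial $P$ put
$$\cE f(P)=\int_{\C^d}f(x)\,e(P(x))\,dx .$$
Polynomials are taken modulo constants, which do not affect $|\cE f|$. We write $\cP_m$ for the polynomials of degree at most $m$, and $\cP_S$ for the span of the $x^\alpha$ with $\alpha\in S$. The nonconstant monomials are declared orthonormal, and subspaces carry the induced Lebesgue measure (unit mass for the zero space). Compact sets $X_0,\dots,X_d\subset\C^d$ are called {\it transversal} if no complex affine hyperplane meets all of them.

\begin{proposition}\label{multi}
Let $d\ge2$, $k\ge5d^4$ and $p>K_{k-1}-d-9$, and let $X_0,\dots,X_d$ be transversal. Then
$$\int_W\prod_{j=0}^d|\cE f_j(P)|^{p/(d+1)}\,dP\le C$$
uniformly over all complex subspaces $W\subset\cP_k$ and all $|f_j|\le\chi_{X_j}$.
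\end{proposition}

The proof uses three lemmas. The first is a complex form of Drury's theorem (cf.\ \cite{BH}). We include the offspring argument, following \cite[\S5]{BOS2}.

\begin{lemma}\label{curve}
If $d=1$, $m\ge1$ and $p>\frac{m(m+1)}2+1$, then $\cE$ maps $L^\infty(\D)$ to $L^p(\cP_m)$.
\end{lemma}

\begin{proof}
The case $m=1$ follows from Plancherel's theorem, so let $m\ge2$. Suppose that the bound holds for some $p\in[1,\infty]$; it does for $p=\infty$. Let $|f|\le\chi_\D$. With $h=(h_2,\dots,h_m)$ and $h_1=0$,
$$(\cE f(P))^m=\int\!\!\int e\Big(\sum_{j}P(t+h_j)\Big)\prod_jf(t+h_j)\,dt\,dh .$$
Put $v(h)=\prod_{i<j}|h_i-h_j|^2$. For dyadic $\tau\lc1$ let $M_\tau(P)$ be the part of this integral where $\tau<v(h)\le2\tau$. Write $v^{-\gamma}=\prod_i\prod_{j\ne i}|h_i-h_j|^{-\gamma}$ and apply H\"older's inequality with $m$ factors. This shows that $v^{-\gamma}$ is locally integrable for $0<\gamma<2/m$, so the relevant $h$ form a set of measure $O(\tau^\gamma)$.

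For fixed $h$, the map $P\mapsto\sum_jP(\cdot+h_j)$ is triangular with diagonal entries $m$. Thus each offspring curve is an affine image of the original one, and Minkowski's inequality gives $\|M_\tau\|_p\lc\tau^\gamma$. The map sending $(t,h)$ to the first $m$ power sums of the $t+h_j$ is at most $m!$ to one and has real Jacobian $c\,v(h)$. By Plancherel's theorem, $\|M_\tau\|_2\lc\tau^{(\gamma-1)/2}$.

By H\"older's inequality, $\sum_\tau M_\tau$ converges in $L^u$ if $\frac1u=\frac\vartheta2+\frac{1-\vartheta}p$ and $0\le\vartheta<\frac{2\gamma}{1+\gamma}$. The bound therefore holds with $mu$ in place of $p$. Let $\beta$ be the supremum of $1/p$ over the admissible $p$. Letting $\vartheta\to4/(m+2)$ gives
$$m\beta\ge\frac2{m+2}+\frac{m-2}{m+2}\,\beta,$$
that is, $\beta\ge2/(m^2+m+2)$.
\end{proof}

A finite nonempty set $S\subset\mathbb N_0^d$ is a {\it symmetric lower set} if it is preserved by permuting the coordinates and by decreasing any positive coordinate. For such a set put
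$$b(S)=\sum_{\alpha\in S}(1+\alpha_d)=\sum_{\alpha\in S}\Big(1+\frac{|\alpha|}d\Big).$$

\begin{lemma}\label{slice}
If $S$ is a symmetric lower set and $p>b(S)$, then $\cE$ maps $L^\infty(\D^d)$ to $L^p(\cP_S)$.
\end{lemma}

\begin{proof}
The case $S=\{0\}$ is trivial, and the case $d=1$ follows from Lemma \ref{curve}. We argue by induction on $d$. Write $x=(t,x')$, and let $S_0\supset\dots\supset S_m$ be the nonempty slices $S_j=\{\alpha':(j,\alpha')\in S\}$. They are symmetric lower sets and $\sum_jb(S_j)=b(S)$. Choose $p_j>b(S_j)$ with $b:=\sum_jp_j<p$. Put $N_j=|S_j|-1$ and $\kappa=\sum_jjN_j$.

Each $P\in\cP_S$ has the form $P_0(t)+Q(t,x')$, where $\deg P_0\le m$ and $Q=\sum_jt^jQ_j(x')$ with $Q_j\in\cP_{S_j}$, $Q_j(0)=0$. For $|f|\le\chi_{\D^d}$ we have
$$\cE f(P)=\int g_Q(t)e(P_0(t))\,dt,\qquad g_Q(t)=\int f(t,x')e(Q(t,x'))\,dx'.$$
Fix distinct $t_0,\dots,t_m$ and let $\pi_j(t)=\prod_{i<j}(t-t_i)$. Then $Q=\sum_j\pi_j(t)R_j(x')$, where $R_j-Q_j$ is a linear combination of $Q_{j+1},\dots,Q_m$. So $R_j\in\cP_{S_j}$, and the change from $(Q_j)$ to $(R_j)$ preserves measure.

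The number $g_Q(t_j)$ depends only on $R_0,\dots,R_j$. We integrate in $R_m,R_{m-1},\dots,R_0$, in that order. At each step we absorb the remaining $R_i$ into $f(t_j,\cdot)$ as a unimodular factor and use the induction hypothesis. The result is
\begin{equation}\label{vand}
\prod_{i<j}|t_i-t_j|^{2N_j}\int\prod_{j=0}^m|g_Q(t_j)|^{p_j}\,dQ\lc1 .
\end{equation}
For dyadic $\rho\lc1$ let $T=T_\rho(Q)=\{t:\rho<|g_Q(t)|\le2\rho\}$. On at least half of $T^{m+1}$ we have $|t_i-t_j|^2\ge c|T|$ for all $i\neq j$. Integrating \eqref{vand} over $\D^{m+1}$ therefore gives
$$\int|T_\rho(Q)|^{\kappa+m+1}\,dQ\lc\rho^{-b}.$$

By symmetry $b(S)=|S|+\kappa+\frac{m(m+1)}2$, and $|S|\ge m+2$. So Lemma \ref{curve} applies with the exponent $p-\kappa-m-1$. Together with the trivial bound $2\rho|T|$ for the integral over $T$, it yields
$$\int\!\!\int\Big|\int_{T_\rho(Q)}g_Q\,e(P_0)\,dt\Big|^p dP_0\,dQ\lc\rho^p\int|T_\rho(Q)|^{\kappa+m+1}dQ\lc\rho^{p-b}.$$
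It remains to take $p$th roots and sum in $\rho$.
\end{proof}

The third lemma is proved in \S\ref{lemmas}. It rests on the semicontinuity theory of complex singularity exponents \cite{DK}. For related uses of degenerations and singularity exponents in the study of push-forward measures see \cite{AA}, \cite{GHS}.

\begin{lemma}\label{stable}
Let $\Psi_0:\C^n\to\C^N$ be a polynomial map and let $\cO\subset\C^n$ be nonempty, bounded and open. Suppose that the push-forward of $\chi_\cO\,dx$ under $\Psi_0$ has an $L^2$ density. Let $u>2$, let $\F$ be $\R$ or $\C$, and let $X\subset\cO\cap\F^n$ be compact. Then
$$\Big\|\int_Xf(x)e(\xi\cdot\Psi(x))\,dx\Big\|_{L^u(\F^N)}\le C\|f\|_\infty,$$
uniformly in $\Psi$, in each of the following cases.

{\rm(a)} $\F=\C$, and $\Psi$ is a polynomial map of bounded degree sufficiently close to $\Psi_0$.

{\rm(b)} $\F=\R$, $\Psi_0$ has real coefficients, and $\Psi:\cO\cap\R^n\to\R^N$ is sufficiently close to $\Psi_0$ in $C^\ell$, for a suitable $\ell$.
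\end{lemma}

\begin{proof}[Proof of Proposition \ref{multi}]
Choose $m$ so that $\kappa=2m-1$ is $k$ or $k+1$, and let
$$S=\{\alpha\in\mathbb N_0^d:|\alpha|+\max_i\alpha_i\le2m\}.$$
Let $s$ be the least integer with $2s>b(S)$. We first show that
\begin{equation}\label{count}
2s(d+1)\le K_{k-1}-d-9 .
\end{equation}
Put $n=2m+1\le k+3$. The map $\alpha\mapsto(n-|\alpha|,\alpha)$ takes $S$ to those $a\in\mathbb N_0^{d+1}$ with $|a|=n$ whose first entry is the strict maximum. Hence
$$(d+1)b(S)\le\sum_{|a|=n}\Big(1+\frac{n-\max a}{d}\Big).$$
The uniform distribution on $\{|a|=n\}$ is obtained by choosing $\theta$ uniformly in the standard simplex, and then choosing $a$ multinomially with mean $n\theta$. The mean of $\max\theta$ is $\frac1{d+1}\sum_{i=1}^{d+1}\frac1i$. By Jensen's inequality the mean of $\max a$ is at least $\frac{11}{6}\frac n{d+1}$. The number of $a$ is $\frac{d+1}nK_n$, and $K_n\le(1+\frac4{k-1})^{d+1}K_{k-1}$. Since $k-1\ge12d(d+1)$,
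\begin{align*}
(d+1)b(S)&\le K_n\Big(1-\frac5{6d}+\frac{d+1}n\Big)\\
&\le K_{k-1}\exp\Big(\frac{5(d+1)}{k-1}-\frac5{6d}\Big)\le K_{k-1}\Big(1-\frac1{3d}\Big).
\end{align*}
As $2s\le b(S)+2$ and $K_{k-1}\ge\binom k2\ge3d(3d+11)$, we obtain \eqref{count}.

Now fix points $z_j\in X_j$ and let $x_0,\dots,x_d$ be the associated barycentric coordinates. Near $z_j$ we use the affine coordinates $y=(x_i)_{i\ne j}$, and write $P^{j}(y)$ for $P-P(z_j)$ in these coordinates. Let $\nu(P)$ be the least degree occurring in any of $P^0,\dots,P^d$. The {\it leading part} of $P$ is the tuple of the homogeneous parts of degree $\nu(P)$ of $P^0,\dots,P^d$. Consider the following $n_\kappa$ elements of $\cP_\kappa$.

(1) The monomials $x_0^{a_0}\cdots x_d^{a_d}$ with $|a|=\kappa$ and $\max a<\kappa$. The $j$th entry of the leading part is $y^\alpha$, $\alpha=(a_i)_{i\ne j}$, if $a_j=\max a$, and is zero otherwise. Here $|\alpha|+\max\alpha\le\kappa$, and the pair $(j,\alpha)$ determines $a$.

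(2) The polynomials $\int_0^{x_i}(t(1-t))^{m-1}dt$, $i=1,\dots,d$. They have $\nu=m$, and the $0$th entry of the leading part is $y_i^m/m$. This monomial does not occur in (1).

All these leading parts lie in $(\cP_S)^{d+1}$, and they are linearly independent. Looking at the terms of least $\nu$ in a linear relation, we see that the polynomials form a basis $\{P_l\}$ of $\cP_\kappa$. For $\lambda>0$ and $y_{j,i}\in\C^d$ define $\Psi_\lambda$ to have the components
$$\lambda^{-\nu(P_l)}\sum_{j=0}^d\sum_{i=1}^sP_l^j(\lambda y_{j,i}).$$
As $\lambda\to0$, $\Psi_\lambda$ converges to $\Psi_0=\pi\circ\Theta$. Here $\Theta$ has the components $\sum_iy_{j,i}^\alpha$ for $0\le j\le d$ and $0\neq\alpha\in S$. The linear map $\pi$ is surjective, by the independence of the leading parts.

The push-forward under $\Theta$ of Lebesgue measure on the unit polydisc has as its Fourier transform the tensor product of $d+1$ copies of $(\cE\chi_{\D^d})^s$. By Lemma \ref{slice} it has an $L^2$ density. It has compact support, so its image under $\pi$ also has an $L^2$ density.

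By \eqref{count}, $u=p/(s(d+1))>2$. Apply Lemma \ref{stable}(a) to $\Psi_\lambda$, for one small $\lambda$, and to product functions. This bounds $\prod_j(\cE f_j)^s$ in $L^u(\cP_\kappa)$ when each $f_j$ is supported in a small neighborhood of $z_j$. Finitely many products of such neighborhoods cover $X_0\times\dots\times X_d$. Cutting the $X_j$ into sufficiently small pieces, we get the same bound for all $|f_j|\le\chi_{X_j}$.

Finally, $\prod_j(\cE f_j)^s$ has Fourier support in a fixed ball, so it is reproduced by convolution with a fixed Schwartz function. Its $L^u$ norm on any subspace is therefore at most a constant times its $L^u(\cP_\kappa)$ norm.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

We first describe the rescalings of $\Phi$. Choose the basis $g_i$ of $V$ and multi-indices $\beta_1,\dots,\beta_r$ of length $k$ so that the coefficient of $x^{\beta_j}$ in $g_i$ is $\delta_{ij}$. Let $\alpha$ run over the $\beta_j$ and the multi-indices with $1\le|\alpha|<k$. By (A), the vectors $\partial^\alpha\Phi(z)/\alpha!$ form a basis of $\R^N$ for $z$ near $0$. Let $A_{z,\lambda}$ be the linear map which takes coordinates in this basis and multiplies the $\alpha$th one by $\lambda^{-|\alpha|}$. Then $|\det A_{z,\lambda}|\approx\lambda^{-dK}$. By Taylor's formula, as $(z,\lambda)\to0$,
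\begin{equation}\label{rescale}
\Phi_{z,\lambda}(x):=A_{z,\lambda}\big(\Phi(z+\lambda x)-\Phi(z)\big)\longrightarrow\Phi_V(x)
\end{equation}
in $C^\infty_{\rm loc}(\R^d)$, where
$$\Phi_V(x)=\big((x^\alpha)_{1\le|\alpha|<k},\,g_1(x),\dots,g_r(x)\big).$$
The polynomials $\eta\cdot\Phi_V$ with $\eta\in\C^N$ form the space $W=\cP_{k-1}\oplus V_\C$.

\begin{lemma}\label{model}
Let $X_1,X_2\subset\C^d$ be compact. Put $K_*=K-\sigma$ if they are disjoint, and $K_*=K$ otherwise. If $p>K_*+d$ and $|f_i|\le\chi_{X_i}$, then
$$\int_W\min_{i=1,2}|\cE f_i(P)|^p\,dP\le C .$$
In the second case only {\rm(B$_0$)} is needed.
\end{lemma}

\begin{proof}
We use the dichotomy of Bourgain and Guth \cite{BG}. Let $B$ be the unit ball of $\C^d$, and consider ellipsoids $\Omega=z+L(B)$ with $L\in GL_d(\C)$. Fix a ball $\Omega_0\supset X_1\cup X_2$. Let $\cA(R)$ be the least constant such that
$$\int_{P\in W,\ |P|\le R}\min_i|\cE f_i(P)|^p\,dP\le\cA(R)\,|\Omega|^{p-K_*}$$
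whenever $|\Omega|\le|\Omega_0|$ and $|f_i|\le\chi_{X_i\cap\Omega}$. It is finite since $|\cE f_i|\le|\Omega|$. We must bound it independently of $R$.

We may assume that $\Omega$ meets both $X_1$ and $X_2$, so that $\|L\|\gc1$ in the disjoint case. The substitution $P\mapsto P(z+L\,\cdot)$ maps $W$ onto the subspace $\cP_{k-1}\oplus(V_\C\circ L)$ of $\cP_k$, and is block triangular with respect to degree. By (B$_\sigma$) its real Jacobian is
\begin{equation}\label{jac}
c\,|\det L|^{2K_{k-1}}\|(g_1\circ L)\wedge\dots\wedge(g_r\circ L)\|^2\gc|\Omega|^{K_*}.
\end{equation}

For small $\delta>0$ fix a partition of $B$ into $n(\delta)$ pieces $\theta$ of diameter at most $\delta$. Let $f_{i,\theta}$ be the restriction of $f_i$ to $z+L(\theta)$, and put $m(P)=\min_i|\cE f_i(P)|$. Call $\theta$ {\it large} at $P$ if $|\cE f_{i,\theta}(P)|\ge m(P)/(2n(\delta))$ for some $i$.

Consider first those $P$ at which some $d+1$ large pieces have transversal closures. There
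$$m(P)\le2n(\delta)\prod_{j=0}^d|\cE f_{i_j,\theta_j}(P)|^{1/(d+1)}$$
for one of finitely many choices of the $i_j$ and $\theta_j$. Note that $p>K_{k-1}-d-9$. By a change of variables, \eqref{jac} and Proposition \ref{multi}, these $P$ contribute at most $C_\delta|\Omega|^{p-K_*}$ to the integral.

At any other $P$, all large pieces lie within $(d+2)\delta$ of one hyperplane. To see this, pick a point in each of them. If these points do not lie in a hyperplane, select $d+1$ of them for which the determinant of the simplex has maximal modulus. The selected points are within $\delta$ of a hyperplane. By Cramer's rule the others are affine combinations of them with coefficients of modulus at most $1$.

Hence the large pieces lie in the $C\delta$-neighborhood of one member of a fixed family of $O(\delta^{-2d})$ complex hyperplanes. Let $\tilde f_i$ be the sum of the $f_{i,\theta}$ over all pieces contained in this neighborhood. Then $|\cE\tilde f_i(P)|\ge m(P)/2$ for $i=1,2$. Both $\tilde f_i$ are supported in one ellipsoid of volume $O(\delta^2|\Omega|)$. Altogether
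$$\cA(R)\le C_\delta+C\delta^{2(p-K_*-d)}\cA(R),$$
with $C$ independent of $\delta$. The lemma follows on taking $\delta$ small.
\end{proof}

For a dyadic subcube $J$ of $U$ let $f_J=f\chi_J$, and let $J^*$ be the concentric cube with $11$ times the side length. Write $J'\sim J$ if $J'\subset J^*$ is a dyadic subcube of the same size as $J$ which does not touch $J$. Extend $f$ by zero outside $U$, and put
$$a=K+\tfrac34,\qquad b_J=\max_{J'\sim J}|Ef_J\,Ef_{J'}|^{1/2},\qquad\mu_J=|J|^{1/a'}\|f\|_{L^a(J^*)},$$
with $b_J=0$ if there is no such $J'$. By H\"older's inequality $b_J\le\mu_J$.

\begin{lemma}\label{bilinear}
If $U$ is small enough, then $\|b_J\|_a^a\lc|J|^{-K}\mu_J^a$ for all $J$.
\end{lemma}

\begin{proof}
Let $I_1=[0,1]^d$ and $I_2=v+I_1$, where $v\in\mathbb Z^d$ and $2\le|v|_\infty\le5$. Take bounded complex neighborhoods $\cO_i$ of $I_i$ with disjoint closures. By Lemma \ref{model}, the smaller of the two functions $|\cE\chi_{\cO_i}|$ lies in $L^p(W)$ for $p>K-d-9$. By the same lemma with $f_1=f_2$, each of them lies in $L^p(W)$ for $p>K+d$. Since they are bounded, H\"older's inequality puts their geometric mean in $L^p(W)$ for $p>K-\frac92$.

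Choose an integer $s$ with $K-\frac92<4s\le K-\frac12$. Then $(\cE\chi_{\cO_1}\,\cE\chi_{\cO_2})^s\in L^2(W)$. This is the hypothesis of Lemma \ref{stable} for
$$\Psi_0(x,y)=\sum_{i=1}^s\big(\Phi_V(x_i)+\Phi_V(y_i)\big),\qquad\cO=\cO_1^s\times\cO_2^s .$$
We apply part (b), with $u=(a-1)/(2s)>2$, to the same sum formed with $\Phi_{z,\lambda}$. By \eqref{rescale}, the extension operator $E'$ of $\Phi_{z,\lambda}$ satisfies
$$\|E'f_1\,E'f_2\|_{(a-1)/2}\lc\|f_1\|_\infty\|f_2\|_\infty,\qquad\operatorname{supp}f_i\subset I_i,$$
uniformly for small $(z,\lambda)$. Interpolation with the trivial bound $L^1\times L^1\to L^\infty$ gives
$$\|E'f_1\,E'f_2\|_{a/2}\lc\|f_1\|_a\|f_2\|_a.$$
For $J=z+\lambda I_1$, a change of variables and a sum over the finitely many $v$ give the assertion.
\end{proof}

We now pass from the bilinear to the linear estimate, by a pointwise variant of the Whitney decomposition of \cite{TVV}. Let $\|f\|_{K+1}=1$ and fix $\xi$. We construct cubes $J_l$ of generation $l$, and unions $G_l\subset3J_l$ of cubes of generation $l$, starting from $G_0=J_0=U$. Among the at most $6^d$ cubes of generation $l+1$ in $G_l$, let $J_{l+1}$ maximize $|Ef_J(\xi)|$. Let $G_{l+1}$ be the union of those which touch $J_{l+1}$, including $J_{l+1}$ itself.

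Every discarded cube $J'$ satisfies $J'\sim J_{l+1}$ and $|Ef_{J'}(\xi)|\le b_{J_{l+1}}(\xi)$. Since $|G_l|\to0$,
$$|Ef(\xi)|\le6^d\sum_lb_{J_l}(\xi).$$
Moreover $J_{l+1}^*\subset J_l^*$, so $\mu_{J_{l+1}}\le2^{-d/a'}\mu_{J_l}$. Consequently
\begin{equation}\label{pointwise}
|Ef|\lc\sum_{j\in\mathbb Z}B_j,\qquad B_j=\sup\{b_J:2^j<\mu_J\le2^{j+1}\}\le2^{j+1}.
\end{equation}

Let $M_af=(M|f|^a)^{1/a}$, where $M$ is the Hardy--Littlewood maximal operator. For $x\in J$ we have $\mu_J\lc|J|\,M_af(x)$. As $a<K+1$,
$$\sum_{\mu_J>t}|J|^{-K}=\int\sum_{J\ni x,\ \mu_J>t}|J|^{-K-1}\,dx\lc\int\Big(\frac{M_af}{t}\Big)^{K+1}dx\lc t^{-K-1}.$$
Lemma \ref{bilinear} now gives $\|B_j\|_a^a\lc2^{j(a-K-1)}$. Given $t>0$, the terms of \eqref{pointwise} with $2^j\le ct$ contribute at most $t/2$ if $c$ is small. Hence
$$|\{|Ef|>t\}|\lc t^{-a}\Big(\sum_{2^j>ct}\|B_j\|_a\Big)^a\lc t^{-K-1},$$
which is \eqref{weak}. Marcinkiewicz interpolation with the $L^1\to L^\infty$ bound gives \eqref{ext} for $p=Kq'>K+1$, where $q<p$. The rest of the range \eqref{range} follows from H\"older's inequality.

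Conversely, suppose that \eqref{ext} holds. If $f$ is the characteristic function of $\{|x|\le\lambda\}$, then by \eqref{rescale} $|Ef|\gc\lambda^d$ on a set of measure $\gc\lambda^{-dK}$. This forces $p\ge Kq'$. Since $E1$ is bounded, the condition $p>K+1$ follows from the next lemma, which is proved in \S\ref{lemmas}. \qed

\begin{lemma}\label{diverge}
If $U$ is small enough, then $E1\notin L^{K+1}(\R^N)$.
\end{lemma}

\section{Examples of manifolds covered by Theorem \ref{main}}\label{examples}

\subsection{}
Let $g$ be a real form of degree $k\ge5d^4$ whose gradient has no zero in $\C^d\setminus\{0\}$, for instance $x_1^k+\dots+x_d^k$. Let
$$\Phi(x)=\big((x^\alpha)_{1\le|\alpha|<k},\,g(x)\big).$$
For every unitary $T$, one of the monomials $x_1^{k-1}x_i$ has a coefficient of size $\gc1$ in $g\circ T$. The singular value decomposition then gives $\|g\circ L\|\gc|\det L|$ when $\|L\|=1$. So (B$_\sigma$) holds with $\sigma=k/d-1\ge2d+9$. The critical exponent is
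$$K+1=\binom{k+d-1}{d+1}+\frac kd+1,$$
which need not be an integer.

\subsection{}
The same conclusion holds near $0$ if we add arbitrary smooth terms of size $O(|x|^{|\alpha|+1})$ to the components $x^\alpha$, and of size $O(|x|^{k+1})$ to $g$. Indeed, this changes neither (A) nor $V$.

\section{Proof of Theorem \ref{generic}}\label{pfgeneric}

Let $h=n_k-n_{k-1}$, so that $0<r<h$. Consider the Grassmannian of $r$-dimensional subspaces of the complexified $\cH_k$. An ordering of the monomials of degree $k$ determines Pl\"ucker coordinates $p_I$, where $I=\{i_1<\dots<i_r\}$. Let $Z$ be the common zero set of those $p_I$ for which
\begin{equation}\label{near}
\sum_l(i_l-l)\le d^2+d .
\end{equation}
The subspaces whose echelon form has pivot set $I$ form a cell of codimension $\sum_l(i_l-l)$, on which $p_I\neq0$. So $Z$ has codimension greater than $d^2+d$. Let $Z^*$ be the Zariski closure of the union of all $GL_d(\C)$-translates of these sets $Z$, over all orderings. It is $GL_d(\C)$-invariant and has codimension greater than $d$.

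We claim that (B$_{2d+9}$) holds if $V_\C\notin Z^*$. By homogeneity assume $\|L\|=1$. Write $L=T_1\Delta T_2$ with $T_1,T_2$ unitary and
$$\Delta=\operatorname{diag}(e^{-w_1},\dots,e^{-w_d}),\qquad0=w_1\le\dots\le w_d .$$
Then $|\det L|=e^{-|w|}$, where $|w|=\sum_iw_i$. Order the monomials $x^\alpha$ so that their weights $w\cdot\alpha$ form a sequence $\omega_1\le\dots\le\omega_h$. There are finitely many orderings and the unitary group is compact. So $\bigwedge_i(g_i\circ T_1)$ has a coordinate $p_I$ of size $\gc1$ with $I$ as in \eqref{near}. Hence
\begin{equation}\label{pl}
\|(g_1\circ L)\wedge\dots\wedge(g_r\circ L)\|\gc\exp\Big(-\sum_l\omega_{i_l}\Big).
\end{equation}

One can pass from any monomial to any other by replacing one factor at a time, so $\omega_{i+1}-\omega_i\le w_d\le|w|$. The mean of the $\omega_i$ is $\bar\omega=k|w|/d$. The function $j\mapsto\sum_{l\le j}(\bar\omega-\omega_l)$ is concave, with value $\bar\omega$ at $j=1$ and value $kw_d-\bar\omega$ at $j=h-1$. Since $w_d\ge|w|/(d-1)$, both values are at least $k|w|/(d(d-1))\ge5d^2|w|$. Therefore
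$$\sum_l\omega_{i_l}\le\Big(\frac{kr}d-5d^2+d^2+d\Big)|w|\le\Big(\frac{kr}d-2d-9\Big)|w| .$$
Together with \eqref{pl} this proves the claim.

The two rank conditions in (A) fail on algebraic sets of jets of codimensions $r+1$ and $h-r+1$. On the complement, the map taking a jet to $V$ is a submersion onto the real Grassmannian, because it is equivariant for $GL(\cH_k)$ acting on the terms of degree $k$. The real points of $Z^*$ have real codimension greater than $d$. This proves (i).

The exceptional set of jets is closed and invariant under changes of coordinates. Under the assumption of (ii) its codimension exceeds $d$. By Thom's transversality theorem, the maps whose jets avoid it at every point of $M$ form an open dense set. For such an embedding, cover $M$ by finitely many of the cubes supplied by Theorem \ref{main}. \qed

\section{Proofs of Lemma \ref{stable} and Lemma \ref{diverge}}\label{lemmas}

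\begin{proof}[{\bf Proof of Lemma \ref{stable}}]
For a polynomial map $G\not\equiv0$ on a complex vector space and a compact set $Z$, let $c_Z(G)$ be the supremum of those $c$ for which $|G|^{-2c}$ is integrable near $Z$. We use two known facts.

(F1) If $Z$ lies in a complex affine subspace $H$ and $G|_H\not\equiv0$, then $c_Z(G)\ge c_Z(G|_H)$. This is \cite[Proposition 2.2]{DK}, applied to $\log|G|$.

(F2) If $G$ has real coefficients, $Z$ consists of real points and $0<c<c_Z(G)$, then $|G|^{-c}$ is integrable over a real neighborhood of $Z$ (cf.\ \cite{S}). To see this, take a log resolution, defined over $\R$, of the ideal generated by the components of $G$. Near each of its real points there are real coordinates $t$ in which $|G|\approx\prod|t_i|^{a_i}$ and the Jacobian has size $\prod|t_i|^{b_i}$, for complex as well as real $t$. There both the complex and the real integrability condition read $ca_i<b_i+1$ for all $i$.

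Let $\nu$ be the real dimension of $\F^N$, and let $Y$ be a compact neighborhood of $X$ in $\cO\cap\F^n$. Put $F(x,y)=\Psi(x)-\Psi(y)$, and define $F_0$ from $\Psi_0$ in the same way. For a map $H$ on $Y^2$ let $m(H,\rho)$ be the measure of the set where $|H|\le\rho$.

{\it Step 1.} We show that for each $\varepsilon>0$, and all $\Psi$ close enough to $\Psi_0$,
\begin{equation}\label{sub}
m(F,\rho)\le C\rho^{\nu-2\varepsilon},\qquad0<\rho<1 .
\end{equation}
Let $a$ range over the polynomial maps $\F^{2n}\to\F^N$ of degree at most $D$, a space of real dimension $D'$. For a large integer $j$ set
$$G(a,v_1,\dots,v_j)=\big((F_0+a)(v_1),\dots,(F_0+a)(v_j)\big),\qquad Z=\{0\}\times Y^{2j}.$$
By the $L^2$ hypothesis, the push-forward of $\chi_{\cO^2}$ under $F_0$ has a bounded density. So $\{|G(0,\cdot)|\le\rho\}$ meets $\cO^{2j}$ in a set of measure $O(\rho^{2Nj})$. Now (F1) gives $c_Z(G)\ge Nj$. Using (F2) if $\F=\R$, we find $\eta>0$ with
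$$\int_{|a|<2\eta}m(F_0+a,\rho)^j\,da\lc\rho^{\nu j-1}.$$
If $|a'-a|\le\rho$, then $m(F_0+a,\rho)\le m(F_0+a',C\rho)$. Averaging over such $a'$, and taking $j>(D'+1)/\varepsilon$, we obtain
\begin{equation}\label{subpoly}
m(F_0+a,\rho)\lc\rho^{\nu-\varepsilon},\qquad|a|<\eta .
\end{equation}
This proves \eqref{sub} in case (a).

In case (b), take $D$ with $2n/(D+1)<\varepsilon$, and $\ell>D$. Cover $Y^2$ by $O(\rho^{-\varepsilon})$ balls of radius $c\rho^{1/(D+1)}$. On each ball, $F-F_0$ differs by at most $\rho$ from its Taylor polynomial $a$ of degree $D$ at the center. If $\Psi$ is close enough to $\Psi_0$, then $|a|<\eta$. Summing \eqref{subpoly} over the balls gives \eqref{sub}.

{\it Step 2.} Let $\chi\ge\chi_X$ be smooth and supported in $Y$, and let $\mu=\Psi_*(\chi\,dx)$. Following Ricci and Stein \cite{RS}, we show that in total variation
\begin{equation}\label{holder}
\|\mu-\mu(\cdot-h)\|\lc|h|^\delta,
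\end{equation}
with $\delta>0$ depending only on $\Psi_0$.

Regard the maps as real maps. By Sard's theorem, some $\nu\times\nu$ minor $J_0$ of the derivative of $\Psi_0$ is a nonzero polynomial, say of degree $\gamma$. Let $J$ be the same minor for $\Psi$. Some directional derivative of $J_0$ of order $\gamma$ is a nonzero constant. If $\ell\geq\gamma+2$ and $\Psi$ is close to $\Psi_0$, the same derivative of $J$ is bounded away from zero. So the set where $|J|\le2\tau$ meets $Y$ in measure $O(\tau^{1/(\gamma+1)})$.

Split $\chi=\chi_1+\chi_2$ by a smooth cutoff in $J/\tau$, so that $|J|\le2\tau$ on the support of $\chi_1$ and $|J|\ge\tau$ on that of $\chi_2$. On the latter set Cramer's rule gives vector fields $w_i$ with $D\Psi\,w_i=e_i$, $|w_i|\lc\tau^{-1}$ and $|\nabla w_i|\lc\tau^{-2}$. Thus
$$\partial_i\Psi_*(\chi_2\,dx)=\Psi_*\big(\operatorname{div}(\chi_2w_i)\,dx\big)$$
has total variation $O(\tau^{-2})$. The left side of \eqref{holder} is therefore $O(\tau^{1/(\gamma+1)}+|h|\tau^{-2})$, and we take $\tau=|h|^{1/3}$.

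{\it Step 3.} Let $\mu_l$ be a mollification of $\mu$ at scale $2^{-l}$. By \eqref{sub} and \eqref{holder},
$$\|\mu_l\|_2\lc2^{l\varepsilon},\qquad\|\mu_{l+1}-\mu_l\|_1\lc2^{-l\delta}.$$
Since $u'<2$, we can choose $\varepsilon$ so small that $\sum_l(\mu_{l+1}-\mu_l)$ converges in $L^{u'}$. Then $\|\mu\|_{u'}\lc1$. As $|\Psi_*(f\chi_X\,dx)|\le\|f\|_\infty\,\mu$, the Hausdorff--Young inequality finishes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Lemma \ref{diverge}}]
We test against wave packets; compare \cite{GIZZ}, \cite{BS}.

First we find $g_*\in V$ with $\partial_vg_*\ne0$ for all real $v\ne0$. Choose $g_*\in V$ so that $v\mapsto\partial_vg_*$ has maximal rank, and suppose that $\partial_vg_*=0$ for some $v\neq0$. For every $g\in V$, the form $\partial_vg$ lies in the range of this map, since otherwise $g_*+tg$ would give a larger rank for small $t\ne0$. Hence $\partial_v^2g=0$ for all $g\in V$. Let $L$ fix $v$ and multiply $v^\perp$ by a small $\delta$. Then (B$_0$) gives $\delta^{(k-1)r}\gc\delta^{(d-1)kr/d}$, which is impossible as $k>d$.

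Identify $\eta\in\R^N$ with the polynomial $\eta\cdot\Phi_V$, and let $g_\eta$ be its part of degree $k$. Write $\eta=(\eta',\eta'')$, where $\eta'$ is the linear part. Let $\varphi(\eta)=\varphi_1(\epsilon\eta')\varphi_2(\eta'')$ with $\varphi_i\in C_c^\infty$ and $\varphi_1(0)=\int\varphi_2=1$. We take $\varphi_2$ supported so near $g_*$ that $\|\partial_vg_\eta\|\gc|v|$ on $\operatorname{supp}\varphi$. Put $\psi(y)=\int\varphi(\eta)e(\eta\cdot y)\,d\eta$. The first factor of $\psi$ is an approximate identity, so $\int\psi(\Phi_V(x))\,dx\to1$ as $\epsilon\to0$. Fix $\epsilon$ for which this integral is not zero.

Write $A=A_{z,\lambda}$. Then
$$\int\varphi(\eta)\,e(-A^t\eta\cdot\Phi(z))\,E1(A^t\eta)\,d\eta=\lambda^d\int_{z+\lambda x\in U}\psi(\Phi_{z,\lambda}(x))\,dx .$$
For small $U$ the map $\Phi$ is bi-Lipschitz on $U$, so $|\Phi_{z,\lambda}(x)|\gc|x|$ in the last integral. By \eqref{rescale} and dominated convergence, the right side has modulus $\gc\lambda^d$ when $|z|,\lambda\le\epsilon_0$, for some $\epsilon_0>0$. With $T_{z,\lambda}=A^t(\operatorname{supp}\varphi)$, H\"older's inequality gives
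\begin{equation}\label{packet}
\int_{T_{z,\lambda}}|E1|^{K+1}\,d\xi\gc\lambda^{d(K+1)}\lambda^{-dK}=\lambda^d .
\end{equation}

Let $\xi=A^t\eta\in T_{z,\lambda}$ and $\phi=\xi\cdot\Phi$. Then $|\xi|\approx\lambda^{-k}$, so $|\nabla^{k+1}\phi|\lc\lambda^{-k}$ on $U$. By \eqref{rescale}, $|\nabla^{k-1}\phi(z)|\lc\lambda^{1-k}$, and $\lambda^k\nabla^k\phi(z)$ is close to $\nabla^kg_\eta$. After decreasing $\epsilon_0$, Taylor's formula gives
$$|\nabla^{k-1}\phi(z')-\nabla^{k-1}\phi(z)|\gc\lambda^{-k}|z-z'|,\qquad|z'|\le\epsilon_0 .$$
So $T_{z,\lambda}$ and $T_{z',\lambda}$ are disjoint if $|z-z'|\ge C\lambda$. Sum \eqref{packet} over $\approx\lambda^{-d}$ points $z$ separated in this way. The result is $\int_{|\xi|\approx\lambda^{-k}}|E1|^{K+1}\gc1$ for all small $\lambda$, which proves the lemma.
\end{proof}

\section{Further results}\label{further}

\subsection{The excluded codimensions}
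Suppose that $N=n_k$ and that (A) holds. Then $V=\cH_k$, and $\Phi_V$ consists of all monomials of degrees $1,\dots,k$. An estimate \eqref{ext} with $p=Kq'$ is invariant under the rescalings \eqref{rescale}, so by Fatou's lemma it passes to $\Phi_V$. For $d=2$ and $k\ge2$, \cite[Theorem 1.2]{BGZZ} shows that $E1\notin L^p$ for $\Phi_V$ when $p<K+2$. The conclusion of Theorem \ref{main} therefore fails for every surface satisfying (A) in these codimensions. For the corresponding lower bound when $d\ge3$ see \cite{BS}.

\subsection{Semistable manifolds}
Without a margin of stability we still locate the critical exponent for bounded densities, up to an error which does not depend on $N$.

\begin{proposition}
Let $d\ge2$ and $k\ge5d^4$, and assume {\rm(A)} and {\rm(B$_0$)}. For each $p>K+d+2$, the operator $E$ maps $L^\infty(U)$ to $L^p(\R^N)$ if $U$ is small enough. For $p<K+1$ this fails for every $U$.
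\end{proposition}

\begin{proof}
Choose an integer $s$ with $K+d<2s\le K+d+2$. By Lemma \ref{model}, $(\cE\chi_{\cO_1})^s\in L^2(W)$ for a complex ball $\cO_1\supset[-1,1]^d$. Apply Lemma \ref{stable}(b), with $u=p/s$, to $\sum_{i\le s}\Phi_{0,\lambda}(x_i)$ for one small $\lambda$. This proves the first assertion.

For the second, add up the characteristic functions of $\approx\lambda^{-d}$ disjoint balls of radius $\lambda$ near $0$, modulated so that their extensions are concentrated far apart. The sum $f$ satisfies $|f|\le1$ and $\|Ef\|_p^p\gc\lambda^{d(p-K-1)}$.
\end{proof}

\end{document}
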